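# A martingale representation theorem for the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geodesic tree of the directed landscape is often compared with the Brownian web. Only the latter is visibly made of Brownian motions, and the landscape is known to be a black noise. We show that the landscape nevertheless has an Itô calculus: every square-integrable functional of it is a stochastic integral against one space-time white noise adapted to its time filtration. For the KPZ fixed point with narrow wedge or Brownian initial data, we also compute the quadratic variation. It is a universal constant times the renormalized collision probability of two geodesics whose environments have a common past and independent futures. The main estimate is a four-replica bound, which holds because four Brownian predators catch a Brownian prey in finite expected time.

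## 1. Introduction

Arratia's system of coalescing Brownian motions [Arr], now called the Brownian web, owes its tractability to a simple fact. As time advances, new information arrives through independent Brownian increments, one for each surviving path. Tóth and Werner [TW] used this structure to analyse the space-filling curve that runs between the web and its dual.

Basu and Bhatia [BB] constructed the corresponding curve for the geodesic tree of the directed landscape [DOV], the central scaling limit of the Kardar-Parisi-Zhang (KPZ) class. They stress that the landscape offers no counterpart of the Brownian construction of the web. Himwich and Parekh [HP] asked whether the landscape is the strong solution of an equation driven by white noise. They proved that it is a black noise, so it is independent of any white noise with which it jointly forms a noise.

This leaves open how information does arrive in the landscape. Its martingales could jump, as those of TASEP do, or fluctuate only on a fractal set of times. In this paper we show that neither happens. All of them are Itô integrals against a white noise, and their quadratic variations can be read off from the geodesics.

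Recall that the directed landscape is a random continuous function $\mathcal L(x,s;y,t)$, $s<t$. It has independent increments over disjoint time intervals and satisfies
$$\mathcal L(x,s;y,t)=\max_z\big(\mathcal L(x,s;z,r)+\mathcal L(z,r;y,t)\big),\qquad s<r<t .$$
The length of a path is the infimum, over partitions of its time interval, of the sum of the values of $\mathcal L$ between consecutive points. A geodesic is a path of maximal length.

### 1.1. The main results

Let $\mathcal F_t$ be the completed $\sigma$-field generated by $\mathcal L$ between times $0$ and $t$. For $F\in L^2(\mathcal F_\infty)$, write $M^F_t=\mathbb E[F\mid\mathcal F_t]$.

**Theorem 1.** *The filtration $(\mathcal F_t)$ is right-continuous and has the following properties.*

1. *For every $F\in L^2(\mathcal F_\infty)$, the martingale $M^F$ is continuous and its quadratic variation $\langle M^F\rangle$ is absolutely continuous.*
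2. *There is an adapted space-time white noise $\xi$ on $\mathbb R\times[0,\infty)$, whose restriction to times after $t$ is independent of $\mathcal F_t$ for every $t$, such that the following holds. For every $F\in L^2(\mathcal F_\infty)$ there is a unique square-integrable predictable field $H$ with*
$$M^F_t=\mathbb EF+\int_0^t\!\!\int_{\mathbb R}H(x,s)\,\xi(dx,ds),\qquad t\ge0 .$$

There is no conflict with [HP], because the increments of $\xi$ on $[s,t]$ are built using the landscape before time $s$ as well.

We next identify the quadratic variation. Let $h_t$ be the KPZ fixed point [MQR] in one of the two cases
$$h_t(y)=\mathcal L(0,0;y,t),\qquad\text{or}\qquad h_t(y)=\max_x\big(B(x)+\mathcal L(x,0;y,t)\big).$$
In the second case, $B$ is an independent two-sided Brownian motion of variance $2$, which we adjoin to $\mathcal F_0$.

Fix points $q_i=(y_i,t_i)$, $1\le i\le k$, with $t_i>0$. Put $Z_i=h_{t_i}(y_i)$ and $F=f(Z)$, where $f$ and its first two derivatives are bounded. For $0<t<t_i$, the geodesic ending at $q_i$ is located at
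$$\gamma_i(t)=\operatorname*{argmax}_x\big(h_t(x)+\mathcal L(x,t;q_i)\big).$$
Define a random signed measure on $\mathbb R$ by
$$\mu_t(A)=\mathbb E\Big[\sum_{i:\,t_i>t}\partial_if(Z)\,\mathbf 1\{\gamma_i(t)\in A\}\ \Big|\ \mathcal F_t\Big].$$
This is the derivative of $M^F_t$ with respect to the profile $h_t$. Its renormalized self-overlap is
$$Q^{\delta,K}_t=\delta^{-1/2}\,(\mu_t\otimes\mu_t)\{(x,x'):|x|\le K,\ |x-x'|\le\delta\}.$$

**Theorem 2.** *There is a universal constant $\kappa\in(0,\infty)$ such that the following holds. For each $K$ and each $t>0$ different from the $t_i$, the variables $Q_t^{\delta,K}$ converge weakly in $L^2(\mathbb P)$ to a limit $Q^K_t$ as $\delta\to0$. As $K\to\infty$, the processes $Q^K$ converge in $L^1(\mathbb P\otimes dt)$ to a process $Q$, and*
$$\langle M^F\rangle_t=\kappa\int_0^tQ_s\,ds .$$

Covariations follow by polarization. In the Brownian case, $h_t$ is distributed as the Busemann function of the downward geodesic tree, and the $\gamma_i$ are branches of that tree [BSS]. Thus Theorem 2 expresses the strength of the noise through collisions between branches of two trees with a common past.

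Taking expectations in Theorem 2 gives an exact variance identity.

**Corollary 3.** *Let $Z=\mathcal L(0,0;0,1)$ and let $\gamma$ be its geodesic. For $t\in(0,1)$, let $Z',\gamma'$ be the same objects after the landscape has been resampled from time $t$ onwards. Then*
$$\operatorname{Var}f(Z)=\kappa\lim_{K\to\infty}\int_0^1\lim_{\delta\to0}\delta^{-1/2}\,\mathbb E\big[f'(Z)f'(Z');\ |\gamma(t)|\le K,\ |\gamma(t)-\gamma'(t)|\le\delta\big]\,dt .$$

We now state the estimate behind Theorem 1. A *cylinder functional* is a variable $F=f(\mathcal L(p_1;q_1),\dots,\mathcal L(p_k;q_k))$, with $f$ as above. The time coordinates of the $p_i$ and $q_i$ are required to be nonnegative, and we call them the *times of $F$*.

**Proposition 4.** *Let $F$ be a cylinder functional, or a functional as in Theorem 2. Let $J\subset(0,\infty)$ be a compact interval containing none of its times. For each $K\ge2$, small $\varepsilon$ and $[t,t+\varepsilon]\subset J$, the increment $\Delta=M^F_{t+\varepsilon}-M^F_t$ has a part $\Delta^K$ with*
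$$\mathbb E(\Delta^K)^4\le C_K\,\varepsilon^2. \tag{1}$$
*Moreover, summing over any family of non-overlapping intervals $[t,t+\varepsilon]$,*
$$\sum\mathbb E(\Delta-\Delta^K)^2\le\chi_F(K)^2,\qquad\text{where }\chi_F(K)\to0\text{ as }K\to\infty. \tag{2}$$

### 1.2. Earlier work and remaining questions

For the KPZ equation, the Clark-Ocone formula expresses quadratic variation as the squared $L^2$ norm of a conditionally averaged polymer density; see for example [CJ]. Theorem 2 is the counterpart of this formula in the scaling limit, where the driving noise has been lost.

The closest earlier estimates are those of Himwich and Parekh [HP] and Himwich [Him]. The latter shows that a time strip of height $\varepsilon$, observed alone, explains a variance of order $\varepsilon^{4/3}$, while resampling it has a mean square effect of order $\varepsilon^{2/3}$. A martingale increment lies between these two quantities. Cutting the strip into boxes of width $\varepsilon^{2/3}$, and studying near-maximizers for independent replicas of the exterior, are ideas from those papers. In our setting the replicas share their past, and this leads to the capture problem of Bramson and Griffeath [BG].

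We rely on the theorem of Ganguly, Ginsburg and Himwich [GGH] that the landscape is a two-dimensional noise, and on Dauvergne's density bound [Dau]. The generator of the stationary KPZ fixed point, with an Itô formula for cylinder functions, is studied in [Gen], which we do not use. By [Rec], the narrow wedge solution generates $(\mathcal F_t)$. So the functionals in Theorem 2 are dense, and their brackets determine all others.

Theorem 1 says that $(\mathcal F_t)$ is *weakly Brownian*. Such a filtration need not be generated by Brownian motions [Tsi], and we do not prove that $\xi$ can be chosen to generate $(\mathcal F_t)$. We also do not compute $\kappa$.

**Notational comments.** All Brownian motions have variance $2$. We write $\delta=\varepsilon^{2/3}$ and $T=1/\delta$. The letters $n,n',N$ range over $\{1,2,4,\dots\}$. Constants $C,c$ may change from line to line, but never depend on $\delta$.

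**Organization of the paper.** Section 2 outlines the proofs and Section 3 collects the results we import. Section 4 contains the main estimates. Theorems 1 and 2 are proved in Sections 5 and 6 respectively.

## 2. Outline of the proofs

### 2.1. The martingale representation

A passage time across the strip $[t,t+\varepsilon]$ has the form
$$\max_{x,y}\big(h(x)+\mathcal L(x,t;y,t+\varepsilon)+g(y)\big),$$
where the past profile $h$ and the future profile $g$ are independent and locally Brownian. A block of width $\delta$ in the strip changes this by about $\sqrt\delta$, and only if $h+g$ is nearly maximal at the block. Let $p_j$ be the probability of this for the $j$th block, given $h$. The conditional variance of a martingale increment is then roughly $\delta\sum_jp_j^2$.

The mean of $\sum_jp_j^2$ is roughly the probability that $h+g_1$ and $h+g_2$ peak at the same block, for independent $g_1,g_2$. A planar wedge computation gives $\delta^{1/2}$. The variance of the increment is therefore of order $\delta^{3/2}=\varepsilon$, as for Brownian motion.

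To rule out a singular quadratic variation, we need the second moment of $\sum_j p_j^2$. This involves four futures, which must all stay below one shared past. Pairs of blocks at macroscopic distance about $\rho$ contribute $\delta\rho^{2\theta-2}$, where $\theta$ is the survival exponent of a prey chased by four predators. The sum over scales converges because $\theta>1$, a theorem of Ratzkin and Treibergs [RT].

### 2.2. The quadratic variation

Both the variance of an increment and the overlap $Q^{\delta,K}_t$ are sums over blocks of local quantities, weighted by the event that two replicas peak near the block. Brownian motion conditioned to stay in a wedge forgets its starting point. Hence all such sums are asymptotically proportional, with a ratio depending only on the local quantities. This ratio is $\kappa$.

## 3. Preliminaries

### 3.1. Required results from the directed landscape literature

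We use freely the translation, reversal and scaling symmetries of $\mathcal L$ [DOV, Lemma 10.2]. The following is a weak form of [DOV, Corollary 10.7] and [GZ, Lemma 3.11].

**Proposition 5.** *There is a random $R\ge1$ with finite moments of all orders such that, for all $x,y$,*
$$|\mathcal L(x,0;y,1)+(x-y)^2|\le R(1+|x|+|y|)^{1/10}.$$
*Further, for $0\le s<t\le1$, every geodesic from $(x,s)$ to $(y,t)$ stays within distance $R(1+|x|+|y|)^{1/10}$ of the interval between $x$ and $y$.*

**Proposition 6** ([Dau, Theorem 1.1 and Corollary 1.2]). *On each compact interval, the law of the increments of $\mathcal L(0,0;\cdot,1)$ has a bounded density with respect to Wiener measure.*

We call a random continuous function $h$ *admissible* if it satisfies the conclusion of Proposition 6, and
$$|h(x)+cx^2|\le\Theta\,(1+|x|)\quad\text{for all }x, \tag{3}$$
for a constant $c\ge0$ and a random $\Theta\ge1$ with all moments finite.

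The profiles $\mathcal L(p;\cdot,t)$ and $\mathcal L(\cdot,t;q)$ are admissible with $c>0$. The constants are uniform when the elapsed time ranges over a compact subset of $(0,\infty)$. For Brownian initial data, $h_t$ has Brownian increments [MQR] and is admissible with $c=0$. Future profiles, denoted by $g$, will always have $c>0$.

For an open rectangle $U$ with sides parallel to the axes, let $\mathcal G(U)$ be the $\sigma$-field generated by the passage times restricted to $U$. These are the suprema of the lengths of paths inside $U$ with given endpoints. For unbounded $U$ we take the join over bounded subrectangles.

**Proposition 7** ([GGH, Theorem 1.9]). *The $\sigma$-fields $\mathcal G(U)$ form a two-dimensional noise. That is, disjoint rectangles give independent $\sigma$-fields, and if a horizontal or vertical line cuts $U$ into $U_1$ and $U_2$, then $\mathcal G(U)=\mathcal G(U_1)\vee\mathcal G(U_2)$ up to null sets.*

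Let $\omega_0$ be a random variable generating $\mathcal G((0,1)^2)$, and let $\omega_j$ be its spatial translate by $j\in\mathbb Z$. The *blocks* $\omega_j$ are i.i.d., and they determine $\mathcal L$ between times $0$ and $1$. Put $S(x,y)=\mathcal L(x,0;y,1)$. A superscript $(j)$ indicates that $\omega_j$ has been replaced by an independent copy. We write $\mathbb E_\omega$ and $\|\cdot\|_{p,\omega}$ for expectations and norms over the blocks and their copies only.

Let $R$ be the larger of the constants of Proposition 5 for $\mathcal L$ and $\mathcal L^{(0)}$. Then
$$S(x,y)\ne S^{(0)}(x,y)\ \Longrightarrow\ \operatorname{dist}\big([x\wedge y,x\vee y],[0,1]\big)\le R(1+|x|+|y|)^{1/10}. \tag{4}$$
Indeed, suppose the distance is larger. For rational points in the open strip close to $(x,0)$ and $(y,1)$, the geodesics of both landscapes stay on one side of the block. Both passage times then equal one restricted passage time that does not involve $\omega_0$. Now use continuity.

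### 3.2. Some basic estimates for Brownian motion

Let $h,h',g_1,\dots,g_4$ be independent Brownian motions started from $0$, and let $\varphi_\alpha=h+g_\alpha$. For $w\in(0,\infty)^2$, let $\mathbb P_w$ be the law of $w-(\varphi_1,\varphi_2)$, and let $\tau$ be its exit time from the quadrant. Since $\varphi_1,\varphi_2$ have correlation $1/2$, a linear map turns this process into planar Brownian motion in a wedge of angle $2\pi/3$.

**Proposition 8.**

1. ([DeB], [Shi], [Gar]) *We have $\mathbb P_w(\tau>1)\le C|w|^{3/2}$. There is a positive function $V$ on the open quadrant, homogeneous of degree $3/2$, such that $\mathbb P_w(\tau>1)\sim V(w)$ as $w\to0$ along any ray. The laws $\mathbb P_w(\,\cdot\mid\tau>1)$ converge weakly on $C([0,1],\mathbb R^2)$ as $w\to0$.*
2. ([RT], with [DeB]) *There is $\theta\in(1,2)$ such that for all $b>0$,*
$$\mathbb P(\varphi_1,\dots,\varphi_4\le b\text{ on }[0,1])\le Cb^{2\theta}.$$

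Part (2) is the statement that the capture time of the prey $-h$ by four predators has a tail exponent greater than $1$. It also holds for the quadruple $(h+g_1,\ h+g_2,\ h'+g_1,\ h'+g_3)$. This follows from Slepian's inequality, since the variances are unchanged and the covariances have only decreased.

When a finite family of independent Brownian motions is under discussion, $\operatorname{osc}(A)$ denotes the sum of their oscillations on the interval $A$.

**Lemma 9.** *For all $p,b,r>0$,*
$$\mathbb E\Big[\big(1+\operatorname{osc}[0,r]/\sqrt r\big)^p;\ \varphi_1,\varphi_2\le b\text{ on }[0,r]\Big]\le C_p\,(b/\sqrt r)^{3/2}.$$

*Proof.* By scaling, take $r=1$. Let $\lambda\ge1$. If $\operatorname{osc}[0,1]>C\lambda$, then $\operatorname{osc}[2^{-k-1},2^{-k}]>\lambda2^{-k/4}$ for some $k\ge0$. This event is independent of the paths on $[0,2^{-k-1}]$. By Proposition 8(1),
$$\mathbb P\big(\operatorname{osc}[0,1]>C\lambda,\ \varphi_1,\varphi_2\le b\text{ on }[0,1]\big)\le C\sum_kb^{3/2}2^{3k/4}e^{-c\lambda^22^{k/2}}\le Cb^{3/2}e^{-c\lambda^2}.$$
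Integrating in $\lambda$ gives the claim. ∎

## 4. The influence of a block

Given profiles $h,g$, we pass to *block units* by replacing $h(x)$ with $\delta^{-1/2}h(\delta x)$, and likewise for $g$. This preserves Wiener measure. The matching rescaling of $\mathcal L$ turns a strip of height $\varepsilon$ into the unit strip.

In block units, put $\varphi=h+g$. For a closed interval $I$ and an integer $j\in I$, define
$$\zeta^I=\max_{x,y\in I}\big(h(x)+S(x,y)+g(y)\big),\qquad d^I(j)=\max_I\varphi-\varphi(j).$$
Let $O_n(j)$ be the sum of the oscillations of $h$ and $g$ on $[j-n,j+n]$, and let
$$o_n(j)=1+\max_{n'\le n}O_{n'}(j)/\sqrt{n'}.$$
Finally, set
$$\psi^I_j(h,g)=\sum_{n\le\sqrt T}n^{-20}\,o_n(j)^{20}\,\mathbf 1\{d^I(j)\le2n\,o_n(j)\}.$$
This is a softened indicator of the event that $\varphi$ is nearly maximal at $j$. It decreases as $I$ grows. We omit $I$ when $I=\mathbb R$.

**Lemma 10.** *Let $h,g$ be deterministic and satisfy (3) in the original units. For fixed $K$, small $\delta$, $|j|\le KT$ and any $I\ni j$,*
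$$\|\zeta^I-\zeta^{I,(j)}\|_{4,\omega}\le C\psi_j^I(h,g)+C\delta^{10}\Theta^{42}.$$

*Proof.* Translate so that $j=0$, and drop $I$ and $j$ from the notation. Let $z$ maximize $\varphi$ on $I$. Enlarge the variable $R$ in (4) so that it also dominates $|S(z,z)|$ and $|S^{(0)}(z,z)|$. Since $z$ is deterministic, the moments of $R$ are bounded independently of $h,g,I$.

Suppose that $\zeta>\zeta^{(0)}$; the opposite case is symmetric. Let $(x,y)$ be a maximizer for $S$, so that $S(x,y)>S^{(0)}(x,y)$. Let $n$ be the least power of two with $n\ge\max(|x|,|y|,C_0R^2)$. Here $C_0$ is an absolute constant, large enough that $R(1+2n)^{1/10}\le n/100$. We make three observations.

- We have $\zeta-\zeta^{(0)}\le S(x,y)-S^{(0)}(x,y)\le n$.
- Comparison with $(z,z)$ gives $\varphi(z)-R\le\zeta\le\varphi(0)+O_n+n/100$. Hence $d\le2no_n$.
- Either $n<2C_0R^2$, or $O_n\ge n^2/20$. To see this, note that if the first alternative fails, then $\max(|x|,|y|)>n/2$. By (4) this forces $|x-y|\ge n/4$. Comparison with $(x,x)$ then gives $g(y)-g(x)\ge(x-y)^2-n/50\ge n^2/20$.

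Since $R$ has all moments, it follows that
$$\|\zeta-\zeta^{(0)}\|_{4,\omega}\le C\sum_n\big(n^{-20}+n\,\mathbf 1\{O_n\ge n^2/20\}\big)\mathbf 1\{d\le2no_n\}.$$
As $n\mathbf 1\{O_n\ge n^2/20\}\le Cn^{-20}o_n^{20}$, the terms with $n\le\sqrt T$ sum to at most $C\psi$.

For $n>\sqrt T$, the bound (3) gives
$$O_n\le C\big(\sqrt\delta\,n+\delta^{3/2}n^2+\delta^{-1/2}\Theta+\sqrt\delta\,\Theta n\big).$$
This is less than $n^2/20$ if $\delta$ is small and $\Theta\le\sqrt n$. So these terms sum to at most
$$C\delta^{10}+C\Theta^2\mathbf 1\{\Theta^2>\sqrt T\}\le C\delta^{10}\Theta^{42}. \qquad ∎$$

The next proposition is the main estimate of the paper.

**Proposition 11.** *Let $h,g_1,g_2$ be independent admissible profiles, and let $I\supset[-(K+1)T,(K+1)T]$. Put*
$$\mathsf w=\delta^{-1/2}\sum_{|j|\le KT}\psi^I_j(h,g_1)\,\psi^I_j(h,g_2).$$
*The following hold uniformly in $I$ and small $\delta$.*

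1. *Each product $\psi_j^I(h,g_1)\psi_j^I(h,g_2)$ has mean at most $C\delta^{3/2}$.*
2. *The variables $\mathbb E[\mathsf w\mid h]$, $\mathbb E[\mathsf w\mid g_1]$ and $\mathbb E[\mathsf w\mid g_2]$ are bounded in $L^2$.*

*Proof.* Replacing $I$ by $[j-T,j+T]$ only increases $\psi_j^I$. The result depends only on increments over $[-K-1,K+1]$ in the original units. So, at the cost of a constant, we may assume that all profiles are Brownian.

Apart from the factor $n^{-20}$, the summands of $\psi_j$ increase with $n$. Hence a product of several $\psi$'s is at most a constant times $\sum_nn^{-20}X_n$, where $X_n$ is the product of their remaining factors at the common scale $n$.

For (1), condition on the increments over $[j-n,j+n]$, and let $o$ be the larger of the two values of $o_n(j)$. On either side of this interval, both $h+g_1$ and $h+g_2$ must rise by at most $3no$ over a length of at least $T/2$. By Proposition 8(1), this has probability at most $C(no)^3T^{-3/2}$. Since $\mathbb Eo^p\le C_p\log(2n)$, we can sum over $n$ to get (1).

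For (2), expand the square of the conditional expectation using independent copies. We obtain five independent Brownian motions and four sums $\varphi_1,\dots,\varphi_4$, for which Proposition 8(2) holds. The pair $(\varphi_1,\varphi_2)$ is attached to a block $j$, and the pair $(\varphi_3,\varphi_4)$ to a block $j'$. Each pair has correlation $1/2$. We claim that if $r=|j-j'|\le T/10$, then the product of the four corresponding $\psi$'s has mean at most
$$C(1+r)^{2\theta-3}\,T^{-2\theta}. \tag{5}$$

Take $j=0$ and $j'=r$, and fix $n\le\sqrt T$. Put
$$o=1+\max_{n'\le n}\big(\operatorname{osc}[-n',n']+\operatorname{osc}[r-n',r+n']\big)/\sqrt{n'}.$$
Then $X_n\le o^{80}\mathbf 1_A$. Here $A$ is the event that, on $[-T/2,T/2]$, each $\varphi_\alpha$ exceeds its value at its own block by at most $2no$. Again $\mathbb Eo^p\le C_p\log(2n)$.

**Case 1: $r>8n$.** Condition on the increments over $[-n,n]$ and $[r-n,r+n]$, which determine $o$. Consider the four *inner* intervals
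$$[-r/4,-n],\qquad[n,r/4],\qquad[3r/4,r-n],\qquad[r+n,5r/4].$$
On the event $A$, along each inner interval and moving away from the adjacent block, the pair attached to that block rises by at most $3no$.

Along the *outer* intervals $[-T/2,-r]$ and $[2r,T/2]$, moving outwards, all four sums rise by at most
$$b=2no+\operatorname{osc}[-r,2r]\le Cno\sqrt r\prod_i\big(1+\operatorname{osc}(A_i)/\sqrt r\big).$$
Here the $A_i$ are the four inner intervals together with $[-r,-r/4]$, $[r/4,3r/4]$ and $[5r/4,2r]$.

Given the increments on $[-r,2r]$, the two outer constraints have probability at most $C(b/\sqrt T)^{4\theta}$, by Proposition 8(2). The increments on the $A_i$ are independent, so we may apply Lemma 9 on each inner interval. The conditional probability of $A$ is thus at most
$$C\,(no/\sqrt r)^{6}\,(no)^{4\theta}\,(r/T)^{2\theta}.$$
Hence $\mathbb EX_n\le Cn^{14}\log(2n)\,r^{2\theta-3}T^{-2\theta}$.

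**Case 2: $r\le8n$.** Use only the outer intervals $\pm[10n,T/2]$, with $b=2no+\operatorname{osc}[-10n,10n]$. This gives $\mathbb EX_n\le Cn^8\log(2n)\,T^{-2\theta}$. In this case we also have $1\le Cn(1+r)^{2\theta-3}$.

Multiplying by $n^{-20}$ and summing over $n$ proves (5).

Now let $j,j'$ range over an interval of length $T/10$. **Because $\theta>1$**, the sum of (5) is at most
$$CT\cdot T^{2\theta-2}\cdot T^{-2\theta}=C\delta .$$
This cancels the factor $\delta^{-1}$ in the square of $\mathsf w$. The range $|j|\le KT$ is covered by $O(K)$ such intervals, so Minkowski's inequality gives (2). ∎

The proof of (1) also shows that the terms with $n>n_0$ or $o>n_0$ contribute at most $\eta(n_0)\delta^{3/2}$, where $\eta(n_0)\to0$ as $n_0\to\infty$. We record this as follows. Write $d_\alpha$ for the function $d$ associated with $h+g_\alpha$. For each $\eta>0$ there is $b$ such that
$$\psi_j(h,g_1)\psi_j(h,g_2)\le C_b\,\mathbf 1\{d_1(j),d_2(j)\le b\}+Y_j,\qquad Y_j\ge0,\quad\mathbb EY_j\le\eta\,\delta^{3/2}. \tag{6}$$

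## 5. Martingale representation: The proof of Theorem 1

*Proof of Proposition 4.* Let $(\omega_j)$ be the blocks of the strip $[t,t+\varepsilon]$, so that $\omega_j$ generates $\mathcal G((j\delta,(j+1)\delta)\times(t,t+\varepsilon))$. Define
$$D_jF=\mathbb E[F\mid\mathcal F_t,(\omega_i)_{i\le j}]-\mathbb E[F\mid\mathcal F_t,(\omega_i)_{i<j}].$$
By Proposition 7, $\Delta=\sum_jD_jF$. We set
$$\Delta^K=\sum_{|j|\le KT}D_jF,\qquad\chi_F(K)=\big\|F-\mathbb E\big[F\,\big|\,\mathcal F_0\vee\mathcal G\big((1-K,K-1)\times(0,\infty)\big)\big]\big\|_2 .$$
Martingale convergence gives $\chi_F(K)\to0$.

The operators $D_j$, over all blocks of a family of non-overlapping strips, are mutually orthogonal projections. Those with $|j|>KT$ annihilate the conditional expectation appearing in $\chi_F(K)$, by Proposition 7. This proves (2).

For (1), only the coordinates of $F$ whose time intervals contain $J$ depend on the strip. Each equals $\sqrt\delta\,\zeta$ for a pair of admissible profiles $(h_i,g_i)$. Here $h_i$ is $\mathcal F_t$-measurable, and $g_i$ depends on the landscape after time $t+\varepsilon$.

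We have $D_jF=\mathbb E[F-F^{(j)}\mid\mathcal F_t,(\omega_i)_{i\le j}]$. So Jensen's and Minkowski's inequalities and Lemma 10 give
$$\|D_jF\|_{4,\omega}\le C\sqrt\delta\sum_i\mathbb E\big[\psi_j(h_i,g_i)+\delta^{10}\Theta^{42}\,\big|\,\mathcal F_t\big].$$
Given $\mathcal F_t$, the $D_jF$ are martingale differences. By Burkholder's and Minkowski's inequalities,
$$\mathbb E[(\Delta^K)^4\mid\mathcal F_t]\le C\Big(\sum_{|j|\le KT}\|D_jF\|_{4,\omega}^2\Big)^2 .$$
Let $\mathsf w_i$ be the variable of Proposition 11 for $h_i$ and two independent copies of $g_i$. Then
$$\sum_{|j|\le KT}\mathbb E[\psi_j(h_i,g_i)\mid\mathcal F_t]^2=\delta^{1/2}\,\mathbb E[\mathsf w_i\mid h_i].$$
Proposition 11(2) now yields $\mathbb E(\Delta^K)^4\le C\delta^3=C\varepsilon^2$, the terms involving $\Theta$ being of much smaller order. ∎

*Proof of Theorem 1(1).* Continuity of $\mathcal L$ gives $\mathcal F_{s-}=\mathcal F_s$ for $s>0$.

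For right-continuity, consider products $F_1F_2$ of bounded variables, where $F_1$ is $\mathcal F_s$-measurable and $F_2$ depends on the landscape after some time $s'>s$. These are total in $L^2$, by continuity and the composition law. For such a product, $\mathbb E[F_1F_2\mid\mathcal F_{s+}]=F_1\mathbb EF_2$. Hence $\mathcal F_{s+}=\mathcal F_s$. We may therefore take every $M^F$ to be càdlàg, and it almost surely has no jump at any given time.

Let $F$ be a cylinder functional and let $J$ be as in Proposition 4. Divide $J$ dyadically into intervals of length $\varepsilon$. Let $\mathsf q_\varepsilon$ be the random step function equal to $\varepsilon^{-1}\Delta^2$ on each of them.

By (1) and (2), $\mathsf q_\varepsilon$ is dominated by the sum of a function bounded in $L^2(\mathbb P\otimes dt)$ and a function of $L^1$ norm at most $2\chi_F(K)^2$. As $K$ is arbitrary, the family $(\mathsf q_\varepsilon)$ is uniformly integrable. It therefore has a weak subsequential limit $\mathsf q$ in $L^1$.

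For dyadic points $s<s'$ of $J$, the integral $\int_s^{s'}\mathsf q_\varepsilon$ converges in probability to the increment $[M^F]_{s'}-[M^F]_s$ of the optional quadratic variation. By uniform integrability, it converges in $L^1$. Thus
$$[M^F]_{s'}-[M^F]_s=\int_s^{s'}\mathsf q .$$
So $[M^F]$ is absolutely continuous on $J$, and in particular $M^F$ has no jumps there. Only finitely many deterministic times have been excluded, so (1) holds for $F$.

Finally, the set of $F$ for which (1) holds is closed in $L^2$. For continuity, this follows from Doob's inequality. Absolute continuity means that $\mathbb E\int\mathbf 1_A\,d\langle M^F\rangle=0$ for every predictable $\mathbb P\otimes dt$-null set $A$, which is also a closed condition. Cylinder functionals are dense, so we are done. ∎

Part (1) persists when an independent $B$ is adjoined to $\mathcal F_0$, because products of a bounded function of $B$ and a function of $\mathcal L$ are total.

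*Proof of Theorem 1(2).* We use the classical multiplicity construction [KW, DV]. Since $L^2(\mathcal F_\infty)$ is separable, there are strongly orthogonal square-integrable martingales $N^1,N^2,\dots$ such that every centred $M^F$ is a sum of stochastic integrals against them. By part (1), they are continuous, and $d\langle N^k\rangle=\sigma_k^2\,dt$ for predictable $\sigma_k\ge0$.

We claim that, $\mathbb P\otimes dt$-almost everywhere, infinitely many $\sigma_k$ are positive. Take a bounded nonconstant $Y$ measurable with respect to $\mathcal G((0,1)\times(0,\eta))$. Such a $Y$ exists, since otherwise Proposition 7 would make $\mathcal L$ deterministic. Let $Y^j$ be its spatial translate by $j\in\mathbb Z$.

By Proposition 7, the martingales $M^{Y^j}$ are i.i.d. and strongly orthogonal. Their bracket densities have positive mean on a set $A\subset(0,\eta)$ of positive Lebesgue measure. For almost every $t\in A$, almost surely, infinitely many of these densities are positive.

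Write $M^{Y^j}=\mathbb EY+\sum_k\int H^j_k\,dN^k$. The vectors $(H^j_k\sigma_k)_k\in\ell^2$ are mutually orthogonal, and at such $t$ infinitely many of them are nonzero. This proves the claim on $A$. Translating $Y$ forward by rational times proves it for almost every $t>\eta$, and $\eta$ is arbitrary.

Let $k_1(t)<k_2(t)<\cdots$ enumerate the indices with $\sigma_k(t)>0$. These are predictable processes. Put
$$W^m=\sum_k\int\mathbf 1\{k_m=k\}\,\sigma_k^{-1}\,dN^k .$$
Then $\langle W^m,W^{m'}\rangle_t=t\,\mathbf 1\{m=m'\}$. By Lévy's characterization, the $W^m$ are independent $(\mathcal F_t)$-Brownian motions of unit variance. Conversely,
$$N^k=\sum_m\int\mathbf 1\{k_m=k\}\,\sigma_k\,dW^m .$$
So $\xi(dx,dt)=\sum_me_m(x)\,dx\,dW^m_t$, for an orthonormal basis $(e_m)$ of $L^2(\mathbb R)$, has the required properties. Uniqueness of $H$ follows from the Itô isometry. ∎

## 6. The quadratic variation: The proof of Theorem 2

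Fix $K$, a time $t>0$ different from the $t_l$, and a bounded $\mathcal F_t$-measurable variable $H$. Collect the relevant past in
$$\Xi_0=\big(h_t,\ H,\ (Z_l)_{t_l<t}\big).$$
Let $\Xi_1,\Xi_2$ be two copies of the family of future profiles $(\mathcal L(\cdot,t;q_l))_{t_l>t}$, independent of each other and of $\mathcal F_t$. Let $Z^\alpha$ be the vector $Z$ computed from $\Xi_0$ and $\Xi_\alpha$.

Fix indices $i,i'$ with $t_i,t_{i'}>t$. Write $h=h_t$, let $g_1$ be the $i$th profile of $\Xi_1$, and let $g_2$ be the $i'$th profile of $\Xi_2$. Put $\varphi_\alpha=h+g_\alpha$ and
$$\Psi=H\,\partial_if(Z^1)\,\partial_{i'}f(Z^2).$$
Each $\varphi_\alpha$ almost surely has a unique maximizer, by local absolute continuity.

For nonnegative variables $e=(e_j)$, define the weighted mean
$$\langle\!\langle e\rangle\!\rangle=\delta^{-1/2}\sum_{|j|\le KT}\mathbb E\big[\psi_j(h,g_1)\,\psi_j(h,g_2)\,e_j\big].$$
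By Proposition 11(2) and the Cauchy-Schwarz inequality,
$$\langle\!\langle|Y|\rangle\!\rangle\le C\|Y\|_2\quad\text{whenever $Y$ is a function of a single }\Xi_\alpha. \tag{7}$$
The same holds with $\psi^I_j$ in place of $\psi_j$, for $I$ as in that proposition.

In particular, we may discard an event of arbitrarily small weighted mean and assume that $(\Xi_0,\Xi_1,\Xi_2)$ lies in a product $\mathcal C$ of compact sets. Here profiles carry the locally uniform topology, and we choose $\mathcal C$ so that the constants $\Theta$ in (3) are bounded on it. On $\mathcal C$, the maximizers of the sums $h+g$ lie in a fixed bounded interval, and $\Psi$ is continuous.

### 6.1. Excluding a distant second peak

Work in block units. Let $e_{j,N}$ be the sum of the following two quantities:

- the indicator that the maximizer of $\varphi_1$ lies outside $(j-N,j+N)$;
- the $\omega$-probability that $h(x)+S(x,y)+g_1(y)$ has a maximizer outside $(j-N,j+N)^2$.

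**Lemma 12.** *We have $\lim_{N\to\infty}\limsup_{\delta\to0}\langle\!\langle e_{\cdot,N}\rangle\!\rangle=0$. The same holds with $g_2$ in place of $g_1$.*

*Proof.* Restrict to $\mathcal C$. By (3) and Proposition 5, there is $K'>K$ such that all maximizers in question have coordinates in $[-K'T,K'T]$, with $\omega$-probability tending to $1$ uniformly on $\mathcal C$. So we need only count maximizers in this window. By (6), we may also replace the weight $\psi_j\psi_j$ by the indicator of $E=\{d_1(j),d_2(j)\le b\}$, for a fixed $b$. Translate so that $j=0$.

Suppose a maximizer $(x,y)$ has $\max(|x|,|y|)\in[r,2r)$, where $r\in[N,2K'T]$ is dyadic. Let $G_r$ be the event that
$$|g_1(u)-g_1(v)|\le r^{1/5}+(u-v)^2/2\quad\text{for all }u,v\in[-2r,2r].$$
On $E\cap G_r\cap\{R\le r^{1/10}\}$, comparison with $(0,0)$ gives
$$b\ge\varphi_1(x)-\varphi_1(0)\ge(x-y)^2/2-4r^{1/5}.$$
For large $N$ this forces $|x|\ge r/2$. Therefore the following event $A_r$ occurs: on one of the intervals $\pm[r/2,2r]$, the maximum of $\varphi_1$ is within $4r^{1/5}$ of $\varphi_1(0)$. On $E$, the event $A_r$ also occurs if the maximizer of $\varphi_1$ has modulus in $[r,2r)$.

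The bad event for $R$ is independent of the profiles, and $\mathbb P(E)\le CT^{-3/2}$. So it contributes at most $Cr^{-1}T^{-3/2}$.

For the other events, retain the constraints of $E$ only on $[-2r-T,2r+T]$. This is a bounded window in the original units, so we may pass to Wiener measure. Given the increments on $[-2r,2r]$, the constraints outside that interval have probability at most
$$C\big(b+\operatorname{osc}[-2r,2r]\big)^3\,T^{-3/2}.$$
A union bound over pairs of unit intervals gives $\mathbb P(G_r^c)\le Cr^{-4}$. By Cauchy-Schwarz, $\mathbb P(E\cap G_r^c)\le Cr^{-1/2}T^{-3/2}$.

For $A_r$, condition on the increments over $[-r/4,r/4]$. The increment of $\varphi_1$ over either of $\pm[r/4,r/2]$ is a Gaussian of variance $r$, independent of the increments further out. So $A_r$ has conditional probability at most $Cr^{-3/10}$. Apply Cauchy-Schwarz to this conditional law, and then Lemma 9 on the two halves of $[-r/4,r/4]$. We obtain
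$$\mathbb P(E\cap A_r)\le C\,r^{-3/20}\cdot r^{-3/2}\cdot r^{3/2}\,T^{-3/2}.$$

Summing over dyadic $r\ge N$ and over $j$, and multiplying by $\delta^{-1/2}$, gives $O(N^{-3/20})$. The implied constant depends on $\mathcal C$ and $b$, but not on $N$ or $\delta$. The lemma follows. ∎

### 6.2. A ratio limit theorem

Let $a$ be a bounded measurable function of the increments of three functions on $[-N,N]$. Let $a_j$ be its value on $(h,g_1,g_2)$, in block units and recentred at $j$. Let $E_{j,N}$ be the event that both $\varphi_1$ and $\varphi_2$ attain their maxima in $(j-N,j+N)$. Define
$$\Lambda_\delta(a)=\delta^{-1/2}\sum_{|j|\le KT}\mathbb E\big[\Psi\,a_j\,\mathbf 1_{E_{j,N}}\big].$$
For three independent Brownian motions, define
$$w_\pm=\Big(\max_{[-N,N]}\varphi_\alpha-\varphi_\alpha(\pm N)\Big)_{\alpha=1,2},\qquad\mathsf c(a)=\mathbb E\big[a\,V(w_+)V(w_-)\big].$$
The constant $\mathsf c(a)$ depends only on $N$ and $a$.

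**Lemma 13.** *There is a number $\nu$, which does not depend on $N$ or $a$, such that $\Lambda_\delta(a)\to\mathsf c(a)\,\nu$ as $\delta\to0$.*

*Proof.* For $K'\ge K+1$, let $E'_{j,N}$ be defined like $E_{j,N}$, but with maxima taken over $I=[-K'T,K'T]$. The term $n=N$ in the definition of $\psi$ shows that
$$\mathbf 1_{E_{j,N}}\le\mathbf 1_{E'_{j,N}}\le C_N\,\psi^I_j(h,g_1)\,\psi^I_j(h,g_2). \tag{8}$$

First suppose that the profiles are Brownian, that $E$ is replaced by $E'$, and that $\Psi$ is a bounded continuous function of the increments on $[-K',K']$ in the original units. Let $j\delta\to x$, and condition on the increments over $[j-N,j+N]$.

In the original units, $E'_{j,N}$ says that two independent planar motions, started at $\sqrt\delta\,w_\pm$, stay in the quadrant for times tending to $\ell_\pm=K'\mp x$. By Proposition 8(1), the probability of this is asymptotic to
$$\delta^{3/2}\,V(w_+)V(w_-)\,(\ell_+\ell_-)^{-3/4},$$
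and it is at most $C\delta^{3/2}|w_+|^{3/2}|w_-|^{3/2}$.

The two conditioned motions converge in law to limits that do not depend on $w_\pm$. The linear combination of $h,g_1,g_2$ that is independent of $(\varphi_1,\varphi_2)$ is unaffected by the conditioning. The middle piece shrinks to a point. By dominated convergence,
$$\delta^{-3/2}\,\mathbb E\big[\Psi a_j\mathbf 1_{E'_{j,N}}\big]\to\mathsf c(a)\,m(x)$$
boundedly, for a function $m$ that does not depend on $N$ or $a$. Summing over $j$ gives the limit $\mathsf c(a)\int_{-K}^Km$.

Next, return to the true profiles, keep $E'$, and let $\Psi=\Psi_0(\Xi_0)\Psi_1(\Xi_1)\Psi_2(\Xi_2)$ with bounded factors. Condition on the increments over $[-K',K']$ and use admissibility. This turns $\Psi$ into a product $\rho_0(h)\rho_1(g_1)\rho_2(g_2)$ of bounded measurable functions, now under Wiener measure. Approximate each $\rho_\alpha$ in $L^2$ by a continuous function with the same bound. By (7) and (8), the resulting error is small uniformly in $\delta$.

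Finally, consider the original $\Psi$. On $\mathcal C$ we have $E'_{j,N}=E_{j,N}$ once $K'$ is large. Also, $\Psi\mathbf 1_{\mathcal C}$ is uniformly approximated by finite linear combinations of products of indicators, obtained by partitioning the three compact sets. The complement of $\mathcal C$ is controlled by (7) and (8).

None of these approximations depends on $N$ or $a$. So for each $\eta>0$ there is a number $\nu_\eta$ such that
$$\limsup_{\delta\to0}|\Lambda_\delta(a)-\mathsf c(a)\nu_\eta|\le C_N\|a\|_\infty\,\eta\quad\text{for all }N,a .$$
Taking $a=1$ shows that $\nu_\eta$ converges as $\eta\to0$, and the lemma follows. ∎

### 6.3. Proof of Theorem 2

We write $\Lambda^{i,i'}_\delta$ and $\nu^{i,i'}$ to show the dependence on the indices.

**Step 1: the overlap.** Take $N=4$. Let $a^\circ$ be the indicator that the maximizer of $\varphi_1$ on $[-4,4]$ lies in $[0,1)$, and that the maximizer of $\varphi_2$ on $[-4,4]$ is within distance $1$ of it. Clearly $\mathsf c(a^\circ)>0$.

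Decompose $Q_t^{\delta,K}$ according to the block that contains the first replica's geodesic. The blocks at $\pm K$ are negligible by Proposition 11(1). Hence
$$\mathbb E[HQ^{\delta,K}_t]=\sum_{i,i'}\Lambda^{i,i'}_\delta(a^\circ)+o(1)\ \longrightarrow\ \mathsf c(a^\circ)\sum_{i,i'}\nu^{i,i'} .$$
By (8) and Proposition 11(2), $Q_t^{\delta,K}$ is bounded in $L^2$. So it converges weakly to some $Q_t^K$, and the limit above equals $\mathbb E[HQ^K_t]$.

The $L^2$ bound is locally uniform in $t$ away from $0$ and the $t_l$. Also, $Q^{\delta,K}$ is predictable, being a Borel function of $t$, $h_t$ and $(Z_l)_{t_l<t}$. The convergence therefore also holds weakly in $L^2(\mathbb P\otimes dt)$ on such time intervals, and $Q^K$ has a predictable version.

**Step 2: a martingale increment.** Let $F^\varepsilon$ be obtained from $F$ by moving each $q_l$ with $t_l>t$ to $q_l+(0,\varepsilon)$. The future profiles of $F^\varepsilon$ at time $t+\varepsilon$ then have the law of $\Xi_1$, whatever the value of $\varepsilon$.

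Let $Z^{\varepsilon,\alpha}$ be the vector computed from $\Xi_0$, the strip and $\Xi_\alpha$, and put $U^\alpha=\delta^{-1/2}f(Z^{\varepsilon,\alpha})$. Write $\Delta_\varepsilon$ and $\Delta^K_\varepsilon$ for the quantities of Proposition 4 associated with $F^\varepsilon$. The $D_jF^\varepsilon$ are orthogonal given $\mathcal F_t$, and $\delta/\varepsilon=\delta^{-1/2}$. Hence
$$\varepsilon^{-1}\mathbb E\big[H(\Delta^K_\varepsilon)^2\big]=\delta^{-1/2}\sum_{|j|\le KT}\mathbb E\big[H\,\mathbb E_\omega[D_jU^1\,D_jU^2]\big], \tag{9}$$
where on the right $D_j$ acts on the blocks only.

For the $l$th profile $g$ of $\Xi_\alpha$, let $\zeta_l$ and $\zeta_{l,j,N}$ be the values of $\zeta^I$ for $I=\mathbb R$ and $I=[j-N,j+N]$ respectively. Let $\iota_{l,j,N}$ be the indicator that $h+g$ is maximized in $(j-N,j+N)$. In (9), we wish to replace $D_jU^\alpha$ by
$$\sum_{l:\,t_l>t}\partial_lf(Z^\alpha)\,\iota_{l,j,N}\,D_j\zeta_{l,j,N}. \tag{10}$$

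By the mean value theorem,
$$U^\alpha-U^{\alpha,(j)}=\sum_{l:\,t_l>t}\big(\partial_lf(Z^\alpha)+r_l\big)\big(\zeta_l-\zeta_l^{(j)}\big),$$
where
$$\|r_l\|_{4,\omega}\le C(e')^{1/4},\qquad e'=\mathbb E_\omega\big[1\wedge|Z^{\varepsilon,\alpha}-Z^\alpha|\big].$$
By Proposition 5 and equicontinuity, $e'\to0$ uniformly on $\mathcal C$. Hence $\langle\!\langle e'\rangle\!\rangle\to0$.

Next, $\zeta_l-\zeta^{(j)}_l$ agrees with $\iota_{l,j,N}(\zeta_{l,j,N}-\zeta_{l,j,N}^{(j)})$ outside an event of $\omega$-probability at most $2e_{j,N}$. Here $e_{j,N}$ is defined as in Section 6.1, for the profile $g$. By Lemma 10, both differences have $\|\cdot\|_{4,\omega}$ norm at most $C\psi_j(h,g)+C\delta^{10}\Theta^{42}$. For the second difference, we use that the local and global values of $d(j)$ agree when $\iota_{l,j,N}=1$.

By Hölder's inequality, the $\|\cdot\|_{2,\omega}$ distance between $D_jU^\alpha$ and (10) is at most
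$$C\sum_l\big(\psi_j(h,g)+\delta^{10}\Theta^{42}\big)(e'+e_{j,N})^{1/4}.$$
So the error made in (9) is bounded by $o(1)$ plus finitely many terms of the form $C\langle\!\langle e'+e_{\cdot,N}\rangle\!\rangle^{1/4}$. By Lemma 12, it vanishes as $\delta\to0$ and then $N\to\infty$.

After the replacement, the right side of (9) is $\sum_{i,i'}\Lambda^{i,i'}_\delta(a^N)$, where
$$a^N(h,g_1,g_2)=\mathbb E_\omega\big[D_0\zeta^{[-N,N]}(h,g_1)\,D_0\zeta^{[-N,N]}(h,g_2)\big].$$
This function depends only on increments over $[-N,N]$. It is bounded, because
$$\big|\zeta^{[-N,N]}-\zeta^{[-N,N],(0)}\big|\le\max_{[-N,N]^2}|S-S^{(0)}| .$$
Put $\kappa_N=\mathsf c(a^N)/\mathsf c(a^\circ)$, a universal sequence. Lemma 13 and Step 1 give
$$\lim_{N\to\infty}\limsup_{\varepsilon\to0}\Big|\varepsilon^{-1}\mathbb E\big[H(\Delta^K_\varepsilon)^2\big]-\kappa_N\,\mathbb E[HQ^K_t]\Big|=0 .$$
If $\mathbb E[HQ_t^K]\ne0$ for some choice of the data, this shows that $(\kappa_N)$ is Cauchy, and we call its limit $\kappa$. If there is no such choice, set $\kappa=0$. In either case,
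$$\varepsilon^{-1}\mathbb E\big[H(\Delta^K_\varepsilon)^2\big]\to\kappa\,\mathbb E[HQ_t^K]. \tag{11}$$

**Step 3: integration in time.** Let $\Gamma^F$ be the density of $\langle M^F\rangle$, which exists by Theorem 1. Fix a compact interval $J\subset(0,\infty)$ containing no $t_l$, and a predictable process $(H_t)$ with $|H_t|\le1$. The functional $F^\varepsilon$ is the same for all $t\in J$, and $F^\varepsilon\to F$ in $L^2$. By the Kunita-Watanabe inequality, $\Gamma^{F^\varepsilon}\to\Gamma^F$ in $L^1(\mathbb P\otimes dt)$. Therefore
$$\varepsilon^{-1}\int_J\mathbb E[H_t\Delta_\varepsilon^2]\,dt=\mathbb E\int_JH_t\,\frac1\varepsilon\int_t^{t+\varepsilon}\Gamma^{F^\varepsilon}_s\,ds\,dt\ \longrightarrow\ \mathbb E\int_JH_t\Gamma^F_t\,dt .$$

The variables $\Delta^K_\varepsilon$ and $\Delta_\varepsilon-\Delta_\varepsilon^K$ are orthogonal given $\mathcal F_t$. Averaging (2) over the offset of a grid of mesh $\varepsilon$ gives
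$$\varepsilon^{-1}\int_J\mathbb E(\Delta_\varepsilon-\Delta^K_\varepsilon)^2\,dt\le\chi_{F^\varepsilon}(K)^2\to\chi_F(K)^2 .$$
The bound (1) holds uniformly for the functionals $F^\varepsilon$, so we may integrate (11) over $J$ by dominated convergence. We conclude that
$$\Big|\mathbb E\int_JH_t\,(\Gamma^F_t-\kappa Q^K_t)\,dt\Big|\le\chi_F(K)^2 .$$
Now take $H_t$ to be the sign of $\Gamma^F_t-\kappa Q_t^K$, and let $J$ exhaust each of the at most $k+1$ gaps between the times of $F$. This gives
$$\mathbb E\int_0^\infty|\Gamma^F_t-\kappa Q^K_t|\,dt\le(k+1)\,\chi_F(K)^2\ \longrightarrow\ 0\qquad(K\to\infty). \tag{12}$$

It remains to show that $\kappa>0$. Take the narrow wedge solution, $k=1$ and $f$ strictly increasing. Then $Q^K\ge0$, while $\mathbb E\int\Gamma^F\,dt=\operatorname{Var}F>0$. So (12) forces $\kappa>0$. The theorem follows from (12), with $Q=\Gamma^F/\kappa$. ∎
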